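\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\def \Z {{\mathbb Z}}
\def \T {{\mathbb T}}
\def \R {{\mathbb R}}
\def \W {{\mathcal W}}
\def \C {{\mathcal C}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}

\begin{document}

\title[Uncountably many invariant center foliations]{An example on $\mathbb T^5$ with uncountably many invariant center foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an open set of dynamically coherent partially hyperbolic diffeomorphisms of $\T^5$, each of which has a continuum of invariant center foliations. This answers a question of Rodriguez Hertz, Rodriguez Hertz and Ures in the negative, and a variant does so for absolute partial hyperbolicity. The same construction gives an open set of diffeomorphisms whose center-stable bundle is tangent to a continuum of foliations, but to no invariant one.
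\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be a diffeomorphism of a closed manifold $M$. It is \emph{partially hyperbolic} if there are an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ and a Riemannian metric for which $Df$ contracts $E^s$, expands $E^u$, and satisfies
\[
\|Df\,v^s\|<\|Df\,v^c\|<\|Df\,v^u\|
\]
for unit vectors $v^\sigma\in E^\sigma$ based at the same point. It is \emph{absolutely} partially hyperbolic if the three terms can be separated by two constants, one smaller and one larger than $1$. It is \emph{dynamically coherent} if $E^{cs}=E^s\oplus E^c$ and $E^{cu}=E^c\oplus E^u$ are tangent to invariant foliations. The intersection of these is then an invariant \emph{center foliation}, that is, one tangent to $E^c$. Our foliations have continuous charts and $C^1$ leaves.

Each of $E^s$ and $E^u$ is tangent to exactly one foliation \cite{bp,hps}. For $E^c$, existence can fail. It fails for algebraic reasons in an example pointed out by Wilkinson \cite{wilk}. It fails for lack of regularity in the examples of F.~Rodriguez Hertz, M.~A.~Rodriguez Hertz and Ures on $\T^3$ \cite{hhu}, and in the later transitive examples of Bonatti, Gogolev, Hammerlindl and Potrie \cite{bghp}. This paper is about uniqueness.

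\begin{question}[{\cite[Question 1.3]{hhu}}]\label{question}
Does a dynamically coherent partially hyperbolic diffeomorphism have only one invariant center foliation?
\end{question}

The question is posed in \cite{hhu} for both pointwise and absolute partial hyperbolicity. It is asked in \cite[Section 7]{survey} under the additional hypothesis of \emph{plaque expansivity}. This means that there is $\delta>0$ such that two bi-infinite $\delta$-pseudo-orbits which jump only along center plaques, and which stay $\delta$-close to each other, lie in the same plaques. It is the hypothesis under which center foliations persist, up to leaf conjugacy, in \cite{hps}.

Uniqueness is known in several situations. Brin \cite{brin} proved it for absolutely partially hyperbolic diffeomorphisms with quasi-isometric strong foliations, which covers all the absolutely partially hyperbolic ones on $\T^3$ \cite{bbi}. Martinchich \cite{mart} proved that the invariant center-stable and center-unstable foliations are unique when $f$ acts quasi-isometrically on a one-dimensional center foliation. In the other direction, Bonatti and Franks \cite{bf} constructed a H\"older vector field tangent to many foliations, with no dynamics involved. The closest earlier dynamical example is the second one in \cite{hhu}, where some curves tangent to $E^c$ do not lie in leaves of the center foliation. Those curves do not form a second foliation.

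We show that the answer is negative, robustly so, and even under plaque expansivity.

\begin{theorem}\label{teo.many}
There is a non-empty $C^1$-open set of dynamically coherent partially hyperbolic diffeomorphisms of $\T^5$, with $\dim E^s=\dim E^c=2$ and $\dim E^u=1$, each of which has invariant center foliations $\W^c_t$, $0<t<1$, such that:
\begin{enumerate}
\item no two of them have a leaf in common;
\item all of them are plaque expansive;
\item they fall into uncountably many classes under homeomorphisms of $\T^5$.
\end{enumerate}
Moreover $\W^c_t=\W^{cs}_t\cap\W^{cu}$, where $\W^{cu}$ is an invariant foliation tangent to $E^{cu}$, and $\W^{cs}_t$, $0<t<1$, is the complete list of invariant foliations tangent to $E^{cs}$.
\end{theorem}

In particular, a diffeomorphism does not determine its leaf conjugacy class. The absolute version of the question has the same answer.

\begin{theorem}\label{teo.abs}
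There is a $C^\infty$ dynamically coherent, absolutely partially hyperbolic diffeomorphism of a closed $8$-manifold with a continuum of invariant center foliations.
\end{theorem}

Several definitions of dynamical coherence are in use; Burns and Wilkinson compare them in \cite{bw}. One of them, adopted for instance in \cite{wilk.icm}, asks only that $E^{cs}$ and $E^{cu}$ be tangent to foliations. Our second example shows that it is strictly weaker than the definition above.

\begin{theorem}\label{teo.none}
There is a non-empty $C^1$-open set of partially hyperbolic diffeomorphisms $f$ of $\T^5$ such that:
\begin{enumerate}
\item $E^{cu}$ is tangent to a foliation, and each of $E^{cs}$ and $E^c$ is tangent to a continuum of foliations;
\item no foliation tangent to $E^{cs}$ is invariant under any $f^k$, $k\ne0$.
\end{enumerate}
In particular, no iterate of $f$ is dynamically coherent.
\end{theorem}

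\subsection{Idea of the construction}
Let $A$ be a hyperbolic automorphism of $\T^2$, and let $L=A^k\times A^k\times id$ on $\T^4\times S^1$. On its unstable plane, with coordinates $(x_1,x_2)$, the map $L$ is a homothety. So it preserves every foliation $tx_1+(1-t)x_2=\mathrm{const}$. Suppose that $f$ is homotopic to $L$ and has a \emph{one-dimensional} unstable cone field transverse to an interval of these foliations. Their pull-backs by $f^n$ then converge to invariant foliations tangent to $E^{cs}$, and the limits differ because their asymptotic directions differ.

The difficulty is to find such an $f$, since a homothety contracts no cone. We take a thin cone around a vector field $X$ which points in the $x_1$-direction in one region and in the $x_2$-direction in another. Both regions become trapping regions, and the circle factor keeps them apart. The circle also serves as a control. The average slope of $X$ varies along it, so fast oscillations in the circle direction bring the image of $X$ back into the cone. This step is a form of Gromov's convex integration \cite{gromov}. Domination has to be produced only on an open set that meets every orbit of $X$, because a reparametrization of the orbits spreads it to the whole manifold.

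The idea of deforming a product with a circle, so that the strong direction changes from one invariant region to another, comes from \cite{hhu}. We obtain the foliations from Franks' semiconjugacy \cite{franks}, as is done in \cite{hhu,potrie,fps}.

\section{Two examples}\label{section.examples}

Both examples come from one construction. Let $A_1,A_2\in SL(2,\Z)$ have eigenvalues $\lambda_i>1>\lambda_i^{-1}$. We let $(k_1,k_2)$ run through a sequence along which
\[
\Lambda_i:=\lambda_i^{k_i}\to\infty\qquad\text{and}\qquad\Lambda_1/\Lambda_2\to1,
\]
and we write $\Lambda=\min(\Lambda_1,\Lambda_2)$. For Theorem \ref{teo.many} we take $A_1=A_2$ and $k_1=k_2$, so that $\Lambda_1=\Lambda_2$. For Theorem \ref{teo.none} we take matrices with $\lambda_1=(3+\sqrt5)/2$ and $\lambda_2=2+\sqrt3$. Then $\log\lambda_1/\log\lambda_2$ is irrational, so such a sequence exists and $\Lambda_1\neq\Lambda_2$.

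Let $M=\T^2\times\T^2\times(\R/40\Z)$, with points $p=(y,s)=(y_1,y_2,s)$, and let
\[
L=A_1^{k_1}\times A_2^{k_2}\times id.
\]
On the $i$-th torus use linear coordinates $y_i=(x_i,w_i)$, with $x_i$ unstable and $w_i$ stable for $A_i$. Write $\partial_i=\partial/\partial x_i$. We scale the coordinates so that:
\begin{itemize}
\item the flow of $\partial_1+\partial_2$ on $\T^4$ is minimal (this excludes only countably many scalings of $x_2$);
\item the two tori have the same area;
\item the square $|x_i|,|w_i|\le100$ embeds in the $i$-th torus.
\end{itemize}
The coordinates $(x_1,w_1,x_2,w_2,s)$ are declared orthonormal, and $TM=M\times\R^5$. We also use
\[
x=\tfrac12(x_1+x_2),\quad\theta=\tfrac12(x_1-x_2),\qquad\partial_x=\partial_1+\partial_2,\quad\partial_\theta=\partial_1-\partial_2.
\]
Let $\pr$ be the orthogonal projection onto the span of $\partial_1,\partial_2$, and let $E$ be the span of $\partial_1,\partial_2,\partial_s$. Throughout, $\{i,j\}=\{1,2\}$.

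Put $s_1=-10$, $s_2=10$, and
\[
B_i(a)=\{|x_i|,\ |w_i|,\ |s-s_i|\le a\}\subset M.
\]
There is no condition on $y_j$. The same inequalities define a set $\widetilde B_i(a)$ in the universal cover $\R^5$. Let $\chi_a$ be a smooth even function, non-increasing on $[0,\infty)$, equal to $1$ on $[-a,a]$ and to $0$ outside $(-a-1,a+1)$. Define
\[
X=a_1\partial_1+a_2\partial_2,\qquad a_i=1-\chi_1(x_i)\chi_1(w_i)\chi_1(s-s_i).
\]
Thus $X=\partial_j$ on $B_i(1)$, and $X=\partial_x$ outside $B_1(2)\cup B_2(2)$. Let $V=V_0\cup V_1\cup V_2$, where
\[
V_0=\{|x-50|,\ |\theta|,\ |w_1|,\ |w_2|<1\},\qquad V_i=\inte B_i(3).
\]
These three sets have disjoint closures.

\emph{Every forward orbit of $X$ meets $V$.} Indeed, $s$ is constant along the orbit. If $|s-s_i|<3$ and the orbit avoided $V_i$, then $y_i$ would move at unit speed along a dense half-line of $\T^2$ while avoiding an open square. For the remaining values of $s$, the flow on $\T^4\times\{s\}$ is minimal, and the orbit meets $V_0$.

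Choose a smooth form $\alpha$ which is at each point a convex combination of $dx_1$ and $dx_2$, with $\alpha=dx_j$ on $B_i(3)$ and $\alpha=dx$ on $V_0$. Then $\alpha(X)=1$, $\|\alpha\|\le1$ and $\|X\|\le2$. Consider the cone fields
\[
\C_r=\{v:\ \|v-\alpha(v)X\|\le r\,\alpha(v)\}.
\]
The rest of this section proves the following statement.

\begin{proposition}\label{prop.main}
There is $r\in(0,\frac14]$ such that, for $(k_1,k_2)$ far enough along the sequence, there is a $C^\infty$ diffeomorphism $f$ homotopic to $L$, with a lift to $\R^5$ also denoted $f$, satisfying:
\begin{enumerate}
\item[(P1)] $Df(\C_r)\subset\C_{r/2}$, and $\alpha(Df\,v)\ge2\alpha(v)$ for $v\in\C_r$.
\item[(P2)] $w_i\circ f=\Lambda_i^{-1}w_i$ for $i=1,2$, and $\|Df^{-1}|_E\|\le\Lambda/4$.
\item[(P3)] $f(\widetilde B_i(1))\subset\widetilde B_i(3/4)$ for $i=1,2$.
\item[(P4)] If $y$ is bounded along the full orbit of $p\in\R^5$, then
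\[
s(p)\le12\ \Rightarrow\ s(f(p))<12,\qquad s(p)\ge-12\ \Rightarrow\ s(f(p))>-12.
\]
\item[(P5)] $\C_r$ contains a vector field $\Theta_*Y$, where $\Theta$ is a smooth diffeomorphism homotopic to the identity, and $Y=b_1(s)\partial_1+b_2(s)\partial_2$ with $b_1,b_2$ smooth and positive.
\end{enumerate}
\end{proposition}

The map will be a composition
\[
f=g\circ T^{-1},\qquad g=\Theta\circ L\circ\Phi\circ Q.
\]
All the factors other than $L$ are homotopic to the identity, and we use the lifts given by their formulas. Recall that a local diffeomorphism of $M$ homotopic to the identity is a diffeomorphism.

\subsection{A criterion for an unstable cone}

\begin{lemma}\label{lemma.T}
There are constants $C_0$, $r\in(0,\frac14]$ and $\eps\in(0,r)$, depending only on $X$, $\alpha$ and $V$, with the following property. Let $g$ be a diffeomorphism of $M$ such that
\begin{enumerate}
\item[(a)] $Dg\,X\in\C_\eps$ at every point;
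\item[(b)] at every point of $V$, $\ \alpha(Dg\,X)\ge1/\eps$ and $\|Dg|_{\ker\alpha}\|\le\eps\,\alpha(Dg\,X)$.
\end{enumerate}
Then there is a smooth diffeomorphism $T$, which moves each point along its $X$-orbit by a time at most $C_0$ and has $\|DT\|\le C_0$, such that $g\circ T^{-1}$ satisfies \textup{(P1)}.
\end{lemma}

\begin{proof}
Let $\varphi_t$ be the flow of $X$. By compactness there are $t_0>0$ and a smooth $\beta\ge0$ supported in $V$ such that $\bar\beta=\int_0^{t_0}\beta\circ\varphi_t\,dt$ is positive everywhere. Put $\beta_t=\beta/(\bar\beta\circ\varphi_{-t})$, so that $\int_0^{t_0}\beta_t\circ\varphi_t\,dt=1$. Define
\[
\psi=\int_0^{t_0}\beta_t\,dt,\qquad\tau=-\int_0^{t_0}\!\!\int_0^t\beta_t\circ\varphi_{t'}\,dt'\,dt.
\]
Then $1+X\tau=\psi\ge0$, and $\psi=0$ outside $V$.

For $0<\delta\le1$ let $T_\delta(p)=\varphi_{(1-\delta)\tau(p)}(p)$. In the splitting $\R X\oplus\ker\alpha$,
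\[
DT_\delta=\begin{pmatrix}\psi_\delta&b\\0&P\end{pmatrix},\qquad\psi_\delta=\delta+(1-\delta)\psi>0,
\]
where $P$ is the map induced on $TM/\R X$ by $D\varphi_t$ at a bounded time $t$. So $T_\delta$ is a diffeomorphism. Let $C_0\ge2$ bound $|\tau|$, $\psi_\delta$, $\|b\|$, $\|P^{-1}\|$ and $\|DT_\delta\|$ for all $\delta$. Put $r=1/(2C_0^2)$ and $\eps=r/20$.

Let $v=X+v_0$ be based at $T_\delta(p)$, with $v_0\in\ker\alpha$ and $\|v_0\|\le r$. Since $\|P^{-1}v_0\|\le1/(2C_0)$, we have
\[
DT_\delta^{-1}v=t(X+v_1),\qquad t\ge\frac1{2\psi_\delta(p)},\qquad v_1\in\ker\alpha,\quad\|v_1\|\le\frac{\psi_\delta(p)}{C_0}\le1.
\]
Let $k=\alpha(D_pg\,X)$, which is positive by (a). We claim that, for $\delta$ small,
\[
\|Dg\,v_1\|\le\eps k\qquad\text{and}\qquad tk\ge\frac1{2C_0\eps}.
\]
For $p\in V$ this follows from (b). For $p\notin V$ we have $\psi_\delta(p)=\delta$, and it suffices to take $\delta$ small in terms of $g$. By (a) it follows that $Dg\,DT_\delta^{-1}v=tk(X+v_2)$ with $\|v_2\|\le2\eps$. This vector lies in $\C_{r/2}$ because $6\eps\le\frac r2(1-2\eps)$, and the value of $\alpha$ on it is at least $(1-2\eps)/(2C_0\eps)\ge2$.
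\end{proof}

We fix these constants and construct $g$. The remaining choices are made in this order: the map $\Theta$; the function $\Gamma$ and the frequency $N$ that define $\Phi$; and finally $(k_1,k_2)$, together with the parameter $\eta$ of $Q$.

\subsection{Straightening the cone field}
For $0<e\le\eps/2$ put $a_i^e=e+(1-e)a_i>0$. The vector field $X^e=a_1^e\partial_1+a_2^e\partial_2$ lies in $\C_{\eps/2}$. Let $1/b_i(s)$ be the mean of $1/a_i^e(\cdot,s)$ over $\T^2$. Then $b_i=1$ for $|s-s_i|\ge2$. On $I_i=[s_i-1,s_i+1]$ the function $b_i$ is a constant $\mu$, the same for $i=1,2$. Since $a_i=0$ on $B_i(1)$, we have $\mu\to0$ as $e\to0$. Fix $e$ so that $\mu\le1/4$.

The direction $\partial_i$ has quadratic irrational slope, so it is Diophantine. By Fourier series, the equation
\[
\partial_i\gamma_i=b_i/a_i^e-1,\qquad\gamma_i(0,s)=0,
\]
has a smooth solution $\gamma_i(y_i,s)$. The map $(y,s)\mapsto(y+\gamma_1\partial_1+\gamma_2\partial_2,s)$ is a diffeomorphism which sends $a_i^e\partial_i$ to $b_i\partial_i$. Let $\Theta$ be its inverse. Then $\Theta_*Y=X^e$ for $Y=b_1\partial_1+b_2\partial_2$, which is (P5). Moreover, $\Theta$ preserves $s$ and the sets $\{y_i=0\}$.

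The field $Y$ is a positive multiple of
\[
\widehat Y=\partial_x+\rho(s)\partial_\theta,\qquad\rho=\frac{b_1-b_2}{b_1+b_2}.
\]
We have $|\rho|\le1$, and
\begin{equation}\label{eq.rho}
\rho=-m\ \text{ on }I_1,\qquad\rho=m\ \text{ on }I_2,\qquad\text{where } m=\frac{1-\mu}{1+\mu}\ge\frac35.
\end{equation}

Let $\Omega_i=\{y_i=0,\ s\in I_i\}$. Let $\mathcal K\subset M\times\R^5$ be the compact set consisting of the vectors $\widehat Y(p)$, $p\in M$, and of the vectors $\partial_j+t\partial_i$, $0\le t\le\mu$, based at points of $\Omega_i$, $i=1,2$. The set $\Omega_i$ is $\Theta$-invariant, and on it $X=\partial_j$ and $D\Theta(\partial_j+t\partial_i)=\partial_j+(te/\mu)\partial_i$. Hence $D\Theta(\mathcal K)\subset\C_{\eps/2}$, and there is $d>0$ such that
\begin{equation}\label{eq.d}
D\Theta\text{ maps the $d$-neighborhood of $\mathcal K$ in $M\times\R^5$ into }\C_\eps.
\end{equation}
Let $C_1\ge1$ bound $\|D\Theta^{\pm1}\|$, and put $\kappa=\eps/(24C_1^2)$.

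\subsection{Flattening the set $V$}
The map $Q$ will be responsible for condition (b). It is the identity outside the three disjoint sets
\[
U_0=\{|x-50|\le12,\ \ |\theta|,|w_1|,|w_2|\le2\},\qquad U_i=\{|x_i|\le12,\ \ |w_i|,|s-s_i|\le5\}.
\]
Let $\zeta$ be a smooth even function, non-increasing on $[0,\infty)$, equal to $1$ on $[-1,1]$ and to $0$ outside $(-12,12)$, with $|\zeta'|\le1/10$.

On $U_0$, in the coordinates $(x,\theta,w_1,w_2,s)$, the map $Q$ changes only $\theta$:
\[
\theta\mapsto\theta\,\bigl(1-(1-\kappa)\,\zeta(x-50)\chi_1(\theta)\chi_1(w_1)\chi_1(w_2)\bigr).
\]
The $\theta$-derivative of this expression is at least $\kappa$, and its $x$-derivative is at most $1/5$ in absolute value. On $V_0$, the map $Q$ multiplies $\theta$ by $\kappa$.

On $U_i$ we define $Q^{-1}$. Take smooth odd non-decreasing functions $J_1,J_2$ such that
\begin{itemize}
\item $J_1=1$ on $[1,\infty)$, and $J_1'\le1/\mu-1$, with equality near $0$;
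\item $J_2(t)=t$ on $[-3,3]$, and $J_2=4$ on $[5,\infty)$.
\end{itemize}
Let $\eta>0$ be so small that $J_1'=1/\mu-1$ on $[-5\eta,5\eta]$, and write $h_a=\chi_a(w_i)\chi_a(s-s_i)$. The map $Q^{-1}$ changes only $x_i$, which it replaces by
\[
R=x_i+\zeta(x_i)\bigl(h_4J_1(x_i)+h_3J_2(x_i/\eta)\bigr).
\]
We have
\begin{equation}\label{eq.R}
\partial_iR=\frac1{c_i}+\frac{h_3}{\eta}J_2'(x_i/\eta),\qquad\frac1{c_i}:=1+h_4J_1'(x_i)-|\zeta'(x_i)|(h_4+4h_3).
\end{equation}
Since $\mu\le c_i\le2$, the map $Q$ is a diffeomorphism. On $V_i$ it multiplies $x_i$ by $(1/\mu+1/\eta)^{-1}<\eta$. Put
\[
\Sigma_i=\{x_i=0,\ \ |w_i|,|s-s_i|\le4\},\qquad\Sigma_i^\eta=\{|x_i|\le5\eta,\ \ |w_i|,|s-s_i|\le4\}.
\]

Let $Z$ be the smooth vector field equal to $Q_*X$ on $U_0$, to $\partial_j+c_i\partial_i$ on $U_i$, and to $\partial_x$ elsewhere. \emph{It does not depend on $\eta$.} We claim that
\begin{equation}\label{eq.QX}
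\begin{aligned}
Q_*X&=Z&&\text{outside }\Sigma_1^\eta\cup\Sigma_2^\eta,\\
Q_*X&=\partial_j+t\partial_i\ \text{ with }0\le t\le\mu&&\text{on }\Sigma_i^\eta.
\end{aligned}
\end{equation}
Indeed, on $U_i$ the coefficient of $\partial_i$ in $Q_*X$ is $(a_i\circ Q^{-1})/\partial_iR$. On $\Sigma_i^\eta$ we have $\partial_iR\ge1/\mu$. Outside $\Sigma_i^\eta$ we have $\partial_iR=1/c_i$, and $a_i\circ Q^{-1}=1$ because $Q(B_i(2))\subset\Sigma_i^\eta$. Note also that $dx(Z)\ge1/2$ and $dx(Q_*X)\ge1/2$.

Let $z=d\theta(Z)/dx(Z)$ be the slope of $Z$. The formulas above give:
\begin{enumerate}
\item[(Z1)] $|z|\le m$ on $M$, with $z=-m$ on $\Sigma_1$ and $z=m$ on $\Sigma_2$.
\item[(Z2)] For each $y$, either $z(y,\cdot)$ is constant, or it vanishes at $s=0$ and $s=\pm20$ and is monotone on each of $[-20,-10]$, $[-10,0]$, $[0,10]$, $[10,20]$.
\end{enumerate}
For (Z2), observe that $J_1'$ and $\zeta'$ are never both non-zero, so $c_i$ is a monotone function of $|s-s_i|$. In particular, the total variation of $z(y,\cdot)$ on the circle is at most $4m$.

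\subsection{Oscillating in the circle direction}
We now look for a diffeomorphism $\Phi$ which takes $Z$ approximately to the direction of $\widehat Y$, up to a component along $\partial_s$. After $L$ is applied, that component will be negligible. The first step is to write $z$ approximately as an average of $\rho$ over a loop of circle diffeomorphisms.

\begin{lemma}\label{lemma.Gamma}
There is a smooth $\Gamma:\T^4\times\R\times(\R/\Z)\to\R$, with $\partial_s\Gamma>0$ and $\Gamma(y,s+40,t)=\Gamma(y,s,t)+40$, such that:
\begin{enumerate}
\item the function $\bar z(y,s)=\int_0^1\rho(\Gamma(y,s,t))\,dt$ satisfies $|\bar z-z|<d/4$;
\item $|\Gamma(y,s,t)-s_i|<1/2$ whenever $x_i=0$ and $|w_i|,|s-s_i|\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both conditions are $C^0$-open, so it is enough to find a continuous $\Gamma$ which is non-decreasing in $s$. We can then smooth it by convolution, and take a convex combination with the function $s$ that gives $s$ a small weight.

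Let $\pi=(1+z/m)/2$. It takes values in $[0,1]$, and its total variation on each circle is at most $2$. So
\[
D_0(y,s)=\int_0^s\max\{-\partial_s\pi(y,s'),0\}\,ds'
\]
satisfies $D_0(y,40)\le1$. Let $\sigma:\R\to\R$ be continuous and non-decreasing, with $\sigma=0$ on $[-14,14]$ and $\sigma(s+40)=\sigma(s)+1$. Put
\[
D=D_0+(1-D_0(y,40))\,\sigma(s),\qquad P=D+\pi.
\]
Both $D$ and $P$ are continuous and non-decreasing in $s$, and they increase by $1$ when $s$ increases by $40$.

If $x_1=0$ and $|w_1|\le4$, then by (Z1) and (Z2) the function $\pi(y,\cdot)$ vanishes on $[-14,-6]$ and is non-decreasing on $[-14,0]$. Hence $D=P=0$ for $s\in[-14,-6]$. In the same way, if $x_2=0$ and $|w_2|\le4$, then $D=0$ and $P=1$ for $s\in[6,14]$.

For small $\delta>0$, let $F$ be the continuous function which equals $n$ on $[n,n+1-\delta]$ for each $n\in\Z$, and is affine on the remaining intervals. Let $\vartheta:\R/\Z\to[0,1-\delta]$ be the tent map, which sends Lebesgue measure to the uniform distribution. Define
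\[
\Gamma(y,s,t)=-10+20\bigl(F(P(y,s)+\vartheta(t))+F(D(y,s)+\vartheta(t))\bigr).
\]
It has the required monotonicity and periodicity, and it equals $s_i$ at the points described in (2).

Fix $(y,s)$. Outside a set of $t$ of measure $O(\delta)$, the two values of $F$ are the integer parts of $P+\vartheta(t)$ and $D+\vartheta(t)$. These integer parts differ by $1$ on a set of measure $\pi+O(\delta)$, and they agree elsewhere. In the first case $\Gamma\equiv s_2$, and in the second $\Gamma\equiv s_1$, modulo $40$. By \eqref{eq.rho}, $\bar z=m(2\pi-1)+O(\delta)=z+O(\delta)$, uniformly in $(y,s)$.
\end{proof}

For $p\in M$ let
\[
K(p,t)=\int_0^t\bigl(\rho(\Gamma(p,t'))-\bar z(p)\bigr)\,dt',
\]
which is $1$-periodic in $t$. The differentials of the homomorphisms $\T^4\to\R/\Z$ form a lattice. So there are homomorphisms $\ell_N$ with $d\ell_N=N\,dx+O(1)$ as $N\to\infty$. Define
\[
u(p)=\frac1NK(p,\ell_N(y)),\qquad\Phi(y,s)=\bigl(y+u(y,s)\,\partial_\theta,\ \Gamma(y,s,\ell_N(y))\bigr).
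\]
Then
\begin{equation}\label{eq.du}
du=\bigl(\rho(s\circ\Phi)-\bar z\bigr)\,dx+O(1/N),\qquad\pr D\Phi\,v=\pr v+du(v)\,\partial_\theta.
\end{equation}
The map $\Phi$ preserves $x$, $w_1$ and $w_2$. Since $d\ell_N(\partial_\theta)=O(1)$, its Jacobian matrix in the variables $(\theta,s)$ is
\[
\begin{pmatrix}1+O(1/N)&O(1/N)\\O(1)&\partial_s\Gamma\end{pmatrix}.
\]
So $\Phi$ is a diffeomorphism for large $N$. For $p\in\Sigma_i$, Lemma \ref{lemma.Gamma}(2) and \eqref{eq.rho} give $\rho(\Gamma(p,t))=\bar z(p)$ for every $t$. Therefore
\begin{equation}\label{eq.slit}
u=0\quad\text{and}\quad du=O(1/N)\qquad\text{on }\Sigma_i.
\end{equation}
We fix $N$ so large that the following hold.
\begin{enumerate}
\item[($\Phi$1)] $\|\pr(D\Phi\,Z)/dx(Z)-\widehat Y\circ\Phi\|<d/2$ on $M$.
\item[($\Phi$2)] $\|\pr D\Phi\,v-v\|<d/2$ for $v=\partial_j+t\partial_i$, $0\le t\le\mu$, based on $\Sigma_i$.
\item[($\Phi$3)] $\|du|_{\ker dx}\|\le\kappa$ on $M$.
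\item[($\Phi$4)] If $q\in\R^5$ and $y(\Phi(q))$ is close enough to $0$, then $s(q)\le12$ implies $s(\Phi(q))<12$, and $s(q)\ge-12$ implies $s(\Phi(q))>-12$.
\end{enumerate}
The first three follow from \eqref{eq.du}, \eqref{eq.slit} and Lemma \ref{lemma.Gamma}(1). For the last, Lemma \ref{lemma.Gamma}(2) gives $\Gamma(y,12,t)<12$ and $\Gamma(y,-12,t)>-12$ for all $t$ and all $y$ in a neighborhood of $0$ independent of $N$. Now use $u=O(1/N)$ and $\partial_s\Gamma>0$.

\subsection{The partially hyperbolic estimates}

\begin{proof}[Proof of Proposition \ref{prop.main}]
The maps $\Theta$ and $\Phi$ are now fixed. Take $\eta=\Lambda^{-3/2}$ and $g=\Theta\circ L\circ\Phi\circ Q$. In this proof $O(\cdot)$ and $o(\cdot)$ refer to the limit along the sequence $(k_1,k_2)$, and are uniform on $M$. Observe that $\Lambda^{-1}DL\to\pr$.

By \eqref{eq.slit}, we have $x_i=O(\eta)$ on $\Phi(\Sigma_i^\eta)$. As $\eta\Lambda\to0$, it follows that
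\begin{equation}\label{eq.core}
y_i=o(1)\quad\text{and}\quad|s-s_i|\le\tfrac12+o(1)\qquad\text{on }L\Phi(\Sigma_i^\eta).
\end{equation}

\emph{Condition} (a). Let $v=Q_*X(q)$. Then $\Lambda^{-1}DL\,D\Phi\,v=\pr D\Phi\,v+o(1)$. If $q\notin\Sigma_1^\eta\cup\Sigma_2^\eta$, divide this vector by $dx(v)$. By \eqref{eq.QX} and ($\Phi$1), the result is within $d/2+o(1)$ of $\widehat Y(L\Phi(q))$, since $\widehat Y$ depends only on $s$. If $q\in\Sigma_i^\eta$, then by \eqref{eq.QX} and ($\Phi$2) the vector is within $d/2+o(1)$ of some $\partial_j+t\partial_i$ with $0\le t\le\mu$. By \eqref{eq.core}, its base point is within $o(1)$ of $\Omega_i$. In both cases \eqref{eq.d} gives $Dg\,X\in\C_\eps$.

\emph{Condition} (b). With the same notation, $dx(D\Phi\,v)=dx(v)\ge1/2$, so $\|DL\,D\Phi\,v\|\ge\Lambda/2$ eventually. The norm is at most $3\alpha$ on $\C_\eps$. Hence
\begin{equation}\label{eq.lower}
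\alpha(Dg\,X)\ge\frac{\Lambda}{6C_1}\quad\text{on }M.
\end{equation}
Now let $v\in\ker\alpha$ be a unit vector based in $V$.

On $V_0$ we have $DQ\,v\in\ker dx$, $\|DQ\,v\|\le1$ and $\|\pr DQ\,v\|\le\kappa$. By ($\Phi$3), $\|\pr D\Phi\,DQ\,v\|\le3\kappa$. So $\|Dg\,v\|\le C_1\Lambda(3\kappa+o(1))$, which is eventually less than $4\kappa C_1\Lambda=\eps\Lambda/(6C_1)$.

On $V_i$ we have $dx_j(v)=0$. So $DQ\,v=v'+O(\eta)$, where $\pr v'=0$ and $\|v'\|\le1$, and this vector is based in $\Sigma_i^\eta$. The direction $v'$ is parallel to $\Sigma_i$, where $u$ vanishes, so $du(v')=O(\eta)$. Thus $\pr D\Phi\,DQ\,v=O(\eta)$ and $\|Dg\,v\|=o(\Lambda)$. Together with \eqref{eq.lower}, this proves (b).

Lemma \ref{lemma.T} now provides $T$, and $f=g\circ T^{-1}$ satisfies (P1). We have already checked (P5).

\emph{Property} (P2). All the factors other than $L$ preserve $w_1$ and $w_2$. Let $v\in E$ be a unit vector, and let $v'=D\Phi^{-1}DL^{-1}D\Theta^{-1}v$. Since
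\[
DL^{-1}D\Theta^{-1}v=O(1)\,\partial_s+O(1/\Lambda),
\]
the vector $v'$ is bounded. By \eqref{eq.R}, $DQ^{-1}$ is the sum of a bounded term and a term $O(1/\eta)\,\partial_i\otimes dx_i$ supported in $\Sigma_i^\eta$. On $\Sigma_i$ the vector $D\Phi\,\partial_s$ is a multiple of $\partial_s$, by \eqref{eq.slit}. Hence $dx_i(v')=O(\eta+1/\Lambda)$ when $v'$ is based in $\Sigma_i^\eta$. As $\|DT\|\le C_0$,
\[
\|Df^{-1}v\|=O\Bigl(1+\frac1{\eta\Lambda}\Bigr)=O(\Lambda^{1/2}),
\]
which is eventually less than $\Lambda/4$.

\emph{Property} (P3). The set $\widetilde B_i(1)$ is invariant under the flow of $X$, hence under $T$. The map $Q$ sends it into the corresponding lift of $\Sigma_i^\eta$. Now use \eqref{eq.core} and the fact that $\Theta$ preserves $s$ and $\{y_i=0\}$.

\emph{Property} (P4). For $p\in\R^5$ put $q=QT^{-1}(p)$. Then
\[
x_i(f(p))=\Lambda_i\,x_i(\Phi(q))+O(1),\qquad x_i(\Phi(q))=x_i(p)+O(1).
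\]
So there is a constant, independent of $\Lambda$, beyond which $|x_i|$ at least doubles at each iterate. Suppose that $y$ is bounded along the full orbit of $p$. Then $x_i=O(1)$ along the orbit, and $w_i=0$ by (P2). The first equation gives $y(\Phi(q))=O(1/\Lambda)$. Since $\Phi$ is the only factor that changes $s$, ($\Phi$4) concludes the proof.
\end{proof}

\section{Robustness of the examples and some conclusions}

\subsection{Robustness}
Fix a diffeomorphism $f_0$ given by Proposition \ref{prop.main}, with $\Lambda\ge4$. From now on $f$ is any diffeomorphism in a small $C^1$-neighborhood of $f_0$, and we work in $\R^5$ with the lift close to that of $f_0$. By (P1), $Df$ maps $\C_r\setminus\{0\}$ into $\inte\C_r$, and multiplies $\alpha$ on it by at least $3/2$.

Write vectors as $v=v_w+v_E\in E^\perp\oplus E$, and consider the constant cone $\C^s=\{\gamma\|v_E\|\le\|v_w\|\}$. By (P2), if $\gamma>0$ is small, every average of matrices $D_pf_0^{-1}$ sends each $v\in\C^s$ to a vector $v'$ with $\|v'_w\|\ge\Lambda\|v_w\|$ and $\gamma\|v'_E\|\le\|v'_w\|/2$. Hence every average of matrices $D_pf^{-1}$ maps $\C^s\setminus\{0\}$ into $\inte\C^s$, and at least doubles $\|v_w\|$ there.

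By the cone criterion \cite{cp}, and with an adapted metric \cite{gour}, $f$ is partially hyperbolic, with $\dim E^s=\dim E^c=2$ and $\dim E^u=1$. The bundle $E^{cs}$ meets $\C_r$ only at $0$. Every vector outside $E^{cs}$ enters $\pm\inte\C_r$ under forward iteration, and every vector outside $E^{cu}$ enters $\inte\C^s$ under backward iteration.

Since $f-L$ is periodic, the limits
\[
H_i=\lim_{n\to\infty}\Lambda_i^{-n}\,x_i\circ f^n,\qquad G_i=\lim_{n\to\infty}\Lambda_i^{-n}\,w_i\circ f^{-n}
\]
are uniform. They are the coordinates of Franks' semiconjugacy. The functions $H_i-x_i$ and $G_i-w_i$ are continuous and periodic, and depend continuously on $f$. Moreover,
\begin{equation}\label{eq.semi}
H_i\circ f=\Lambda_iH_i,\qquad G_i\circ f=\Lambda_i^{-1}G_i.
\end{equation}
Write $G=(G_1,G_2)$. By (P3), the set $\widetilde B_i(1)$ is forward invariant under $f$, so
\begin{equation}\label{eq.flat}
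H_i=0\quad\text{on }\widetilde B_i(1).
\end{equation}

\begin{lemma}\label{lemma.bounded}
If $G(p)=0$, then the backward orbit of $p$ is bounded in $\R^5$.
\end{lemma}

\begin{proof}
For $f_0$, the two implications in (P4) hold on $\{H_1=H_2=0,\ G=0\}$. Since $s\circ f-s$ is bounded, they can fail only for $s$ in a bounded interval. By compactness, they hold for all $f$ near $f_0$ on a set $\{|H_1|,|H_2|,\|G\|\le\delta\}$ with $\delta>0$. By \eqref{eq.semi}, $f^{-n}(p)$ lies in this set for all $n$ larger than some $n_0$. In particular $y(f^{-n}(p))$ is bounded. Along an orbit segment in this set, $s$ cannot cross a point of $12+40\Z$ upwards, nor a point of $-12+40\Z$ downwards. So $s$ changes by at most $40$ along the segment.
\end{proof}

\begin{lemma}\label{lemma.monotone}
\begin{enumerate}
\item If $q-p\in\C^s\setminus\{0\}$, then $G(p)\ne G(q)$.
\item Along a $C^1$ arc with velocity in $\C_r\setminus\{0\}$, both $H_1$ and $H_2$ are non-decreasing, and $aH_1+bH_2$ is strictly increasing for all $a,b>0$.
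\end{enumerate}
\end{lemma}

\begin{proof}
(1) The vector $f^{-1}(q)-f^{-1}(p)$ is the image of $q-p$ under an average of derivatives of $f^{-1}$. By induction, the $w$-component of $f^{-n}(q)-f^{-n}(p)$ is unbounded. If $G(p)=G(q)$ it would be bounded, by \eqref{eq.semi}.

(2) We first show that $x_i$ decreases by at most $4$ between the ends of any such arc. Project the arc to the $(x_i,w_i,s)$-space. The lifts of $B_i(2)$ become cubes of side $4$, at mutual distance at least $36$. Outside the cubes $a_i=1$, and since $r\le1/4$, the coordinate $x_i$ increases there by at least half of the projected length. Between the first and the last visit to a given cube, $x_i$ decreases by at most $4$. Between that last visit and the next visit to a cube, it increases by at least $18$. This proves the claim.

The forward iterates of the arc also have velocity in $\C_r$. So the increment of $H_i$ along the arc is at least $\lim_n(-4\Lambda_i^{-n})=0$. Finally, $dx\ge\alpha/4$ on $\C_r$, so the increment of $x_1+x_2$ along the $n$-th iterate tends to infinity. The same is then true of $H_1+H_2$. By \eqref{eq.semi}, one of $H_1,H_2$ has a positive increment along the original arc. All this applies to every subarc.
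\end{proof}

\subsection{A continuum of foliations}
Let $\Psi:\R^5\to\R^k$ be continuous. A \emph{limit secant} of $\Psi$ at $p$ is a limit of lines $\R(q_n-p_n)$, where $p_n\ne q_n$ both tend to $p$ and $\Psi(p_n)=\Psi(q_n)$.

\begin{lemma}\label{lemma.secant}
Let $F$ be a continuous plane field of codimension $k$ which contains every limit secant of $\Psi$. Then near each point, $\Psi$ is the transverse coordinate of a foliation chart whose plaques are $C^1$ and tangent to $F$.
\end{lemma}

\begin{proof}
Let $\pi_p$ be the orthogonal projection onto $F(p)$. The map $(\pi_p,\Psi)$ is injective near $p$, since otherwise there would be a limit secant orthogonal to $F(p)$. By invariance of domain, it is a homeomorphism from a neighborhood of $p$ onto a product of balls. The level sets of $\Psi$ in this neighborhood are graphs of continuous functions over a ball in $F(p)$. At a point $q$ of such a graph, all limit secants lie in $F(q)$, which is the graph of a linear map over $F(p)$. So the function is differentiable there, with that linear map as its derivative. It is $C^1$ because $F$ is continuous.
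\end{proof}

For $0<t<1$ let
\[
H^t=tH_1+(1-t)H_2,\qquad\Pi_t=\{tx_1+(1-t)x_2=0,\ w_1=w_2=0\}\subset\R^5.
\]

\begin{proposition}\label{prop.foliations}
The components of the level sets of $H^t$, $G$ and $(H^t,G)$ project to foliations $\W^{cs}_t$, $\W^{cu}$ and $\W^c_t$ of $M$, tangent to $E^{cs}$, $E^{cu}$ and $E^c$ respectively. Each level set of $G$ is a graph over $E$. Each level set of $(H^t,G)$ is connected, and is at finite Hausdorff distance from $\Pi_t$.
\end{proposition}

\begin{proof}
Consider the limit secants of all the functions $aH_1+bH_2$ with $a,b>0$. By \eqref{eq.semi} they form a $Df$-invariant set. None of them meets $\inte\C_r$, by Lemma \ref{lemma.monotone}(2) applied to short straight segments. So they all lie in $E^{cs}$. In the same way, the limit secants of $G$ form an invariant set which misses $\inte\C^s$, so they lie in $E^{cu}$. Those of $(H^t,G)$ then lie in $E^c$. Lemma \ref{lemma.secant} gives three foliations of $\R^5$. They descend to $M$, because deck translations change $H^t$ and $G$ by constants.

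On each affine plane parallel to $E^\perp$, the map $G$ is injective by Lemma \ref{lemma.monotone}(1), and is at bounded distance from $(w_1,w_2)$. So it is a homeomorphism onto $\R^2$. Therefore each level set of $G$ is a continuous graph over $E$, and is connected.

By \eqref{eq.semi}, $G$ is constant on unstable leaves. Along an unstable leaf oriented by $\C_r$, the function $x_1+x_2$ runs from $-\infty$ to $+\infty$. By Lemma \ref{lemma.monotone}(2), $H^t$ then maps the leaf homeomorphically onto $\R$. So each unstable leaf meets $\{H^t=c\}$ exactly once, and transversely. Sliding along unstable leaves maps a level set of $G$ continuously onto its intersection with $\{H^t=c\}$, which is thus connected.

Finally, $(H_1,G_1,H_2,G_2,s):\R^5\to\R^5$ is at bounded distance from the identity, hence onto. The level sets of $(H^t,G)$ are the preimages of the translates of $\Pi_t$ under this map. This gives the last assertion.
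\end{proof}

The planes $\Pi_t$ are pairwise distinct. So no two of the foliations $\W^c_t$ share a leaf, and the foliations $\W^{cs}_t$ are pairwise distinct too.

\subsection{The invariant center-stable foliations}
We now determine which foliations tangent to $E^{cs}$ are invariant. Comparing leaves with linear hyperplanes is a standard technique on $\T^3$; see \cite{bbi,potrie}.

\begin{proposition}\label{prop.classification}
Let $\mathcal F$ be a foliation tangent to $E^{cs}$ and invariant under $f^k$ for some $k\ge1$. Then $\Lambda_1=\Lambda_2$, and $\mathcal F=\W^{cs}_t$ for some $t\in(0,1)$.
\end{proposition}

\begin{proof}
We lift $\mathcal F$ to $\R^5$.

\emph{Step 1: each leaf meets each orbit of $\Theta_*Y$ exactly once.} Let $S$ be the image of a leaf under $\Theta^{-1}$. It is complete for the induced metric, and by (P5) it is uniformly transverse to $\widehat Y=\partial_x+\rho(s)\partial_\theta$. The orbits of $\widehat Y$ are the fibers of
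\[
\varpi=(\theta-\rho(s)x,\ w_1,\ w_2,\ s):\R^5\to\R^4.
\]
For $v$ tangent to $S$,
\[
\|v\|\le C\|v-dx(v)\widehat Y\|\le C'(1+|x|)\,\|D\varpi\,v\|.
\]
By Gronwall's inequality, $|x|$ stays bounded along any lift to $S$ of a path of finite length in $\R^4$. So the lift has finite length, and by completeness it can be continued to the end of the path. Hence the local diffeomorphism $\varpi|_S$ is a covering of $\R^4$, and therefore a diffeomorphism.

It follows that the leaf space $\mathcal L$ is a line, which every orbit of $\Theta_*Y$ parametrizes increasingly. The map $f^k$ and the deck group $\Delta\cong\Z^5$ act on $\mathcal L$ by increasing homeomorphisms, because they preserve the co-orientation given by $\C_r$.

\emph{Step 2: the leaves follow an invariant hyperplane.} No leaf is fixed by all of $\Delta$, since $\Z^5$ cannot act freely and properly on $\R^4$. Finitely many commuting increasing homeomorphisms of a line, each with a fixed point, have a common fixed point. So some $\gamma_0\in\Delta$ has no fixed point in $\mathcal L$.

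The abelian group $\Delta$ preserves a probability measure on the circle $\mathcal L/\langle\gamma_0\rangle$. Lift it to $\mathcal L$, and let $\nu$ be a distribution function of the lift. Then $\nu$ is non-decreasing and tends to $\pm\infty$ at the two ends of $\mathcal L$. Moreover $\nu\circ\gamma=\nu+\omega(\gamma)$ for $\gamma\in\Delta$, where $\omega:\Delta\to\R$ is a homomorphism. Extend $\omega$ to a linear functional on $\R^5$, and regard $\nu$ as a function on $\R^5$. The difference $\nu-\omega$ is periodic and locally bounded, hence bounded.

Thus $\omega$ is bounded on each leaf, and tends to $+\infty$ along each orbit of $\Theta_*Y$. Since $\Theta$ is at bounded distance from the identity, $\omega(Y(s))>0$ for every $s$, and this is uniform by compactness. So the orbits of the points of $\ker\omega$ reach a given leaf in bounded time. Each leaf is therefore at finite Hausdorff distance from $\ker\omega$.

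As $f^k-L^k$ is bounded, $L^k$ preserves $\ker\omega$, that is, $\omega\circ L^k=c\,\omega$ for some $c$. Since $\omega(Y)\ne0$, the number $c$ is $\Lambda_1^k$ or $\Lambda_2^k$. Hence $\omega=\omega_1x_1+\omega_2x_2$, and $\omega_1\omega_2\ne0$ is possible only if $\Lambda_1=\Lambda_2$. The continuous function
\[
H=\omega_1H_1+\omega_2H_2=\lim_{n\to\infty}c^{-n}\,\omega\circ f^{kn}=\lim_{n\to\infty}c^{-n}\,\nu\circ f^{kn}
\]
is constant on leaves. On $\mathcal L$ it is non-decreasing and proper.

\emph{Step 3: $f^k$ fixes at most one leaf.} Let $\ell$ be a fixed leaf. The set $\{G=0\}$ is connected, and $\omega$ is unbounded above and below on it. So it meets every leaf, and we can pick $p\in\ell$ with $G(p)=0$. An unstable arc centered at $p$ crosses a neighborhood $I$ of $\ell$ in $\mathcal L$. The lengths of its iterates under $f^{-k}$ tend to $0$. These iterates contain the points $f^{-kn}(p)\in\ell$, which stay in a compact set by Lemma \ref{lemma.bounded}. Since the projection $\R^5\to\mathcal L$ is continuous, $f^{-kn}(I)$ shrinks to $\ell$. So every fixed point in $\mathcal L$ is repelling. An increasing homeomorphism of a line with this property has at most one fixed point.

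\emph{Step 4: $\omega_1$ and $\omega_2$ are positive.} Take an orbit arc of $\Theta_*Y$ inside $\widetilde B_i(1)$. Along it $H_i=0$ by \eqref{eq.flat}, and so $H_j$ is strictly increasing by Lemma \ref{lemma.monotone}. Since $H$ is non-decreasing, $\omega_j\ge0$. Suppose that $\omega_j=0$. Then $H$ vanishes on $\widetilde B_i(1)$, so its zero set in $\mathcal L$ is a non-degenerate compact interval. This interval is $f^k$-invariant, so both of its endpoints are fixed. This contradicts Step 3.

Hence $\Lambda_1=\Lambda_2$, and $H$ is a positive multiple of some $H^t$. Each leaf of $\mathcal F$ is then an open subset of a leaf of $\W^{cs}_t$, and the two foliations coincide.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.many}]
Take $\Lambda_1=\Lambda_2=\Lambda$. By \eqref{eq.semi}, $H^t\circ f=\Lambda H^t$ and $G\circ f=\Lambda^{-1}G$. So all the foliations of Proposition \ref{prop.foliations} are invariant, and $f$ is dynamically coherent. We have already seen (1), and the last assertion of the theorem follows from Proposition \ref{prop.classification}.

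For (2), lift two nearby pseudo-orbits that jump along plaques of $\W^c_t$ to nearby pseudo-orbits $p_n,q_n$ in $\R^5$. Then
\[
H^t(p_n)-H^t(q_n)=\Lambda^n\bigl(H^t(p_0)-H^t(q_0)\bigr),\qquad G(p_n)-G(q_n)=\Lambda^{-n}\bigl(G(p_0)-G(q_0)\bigr).
\]
Both sequences are bounded for $n\in\Z$, so they vanish. Cover $M$ by finitely many of the charts of Lemma \ref{lemma.secant}. If the pseudo-orbits are close enough, $p_n$ and $q_n$ lie in a common chart, and hence in a common plaque.

For (3), a homeomorphism of $\T^5$ has a lift at bounded distance from a linear automorphism of the lattice $\Delta$. If the homeomorphism sends $\W^c_t$ to $\W^c_{t'}$, then by Proposition \ref{prop.foliations} the automorphism sends $\Pi_t$ to $\Pi_{t'}$. There are only countably many automorphisms, so each class is countable.
\end{proof}

\begin{proof}[Proof of Theorem \ref{teo.none}]
Take $\Lambda_1\ne\Lambda_2$. Then (1) follows from Proposition \ref{prop.foliations}, and (2) from Proposition \ref{prop.classification}.
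\end{proof}

In this second example $f$ permutes the foliations $\W^{cs}_t$, multiplying $t/(1-t)$ by $\Lambda_2/\Lambda_1$. The only fixed parameters would be $t=0$ and $t=1$, and for these some level sets have interior, by \eqref{eq.flat}.

\subsection{An absolutely partially hyperbolic example}
Because $E^u$ is one-dimensional, a suitable suspension turns its pointwise domination into absolute domination. The choice of roof function imitates Parry's synchronization of hyperbolic flows \cite{parry}.

\begin{proof}[Proof of Theorem \ref{teo.abs}]
Let $f$ be a $C^\infty$ diffeomorphism as in Theorem \ref{teo.many}, with an adapted metric. Choose a smooth $R:M\to(0,\infty)$ such that
\[
\max\{1,\|Df|_{E^{cs}_p}\|\}<e^{R(p)}<\|Df|_{E^u_p}\|\qquad\text{for all }p.
\]
By compactness there is $\delta\in(0,1)$ with $\|Df|_{E^{cs}}\|\le e^{(1-\delta)R}$ and $\|Df|_{E^u}\|\ge e^{(1+\delta)R}$. Let $\phi_\tau$ be the suspension flow of $f$ with roof function $R$, on a closed $6$-manifold $\widehat M$. The bundle $E^{cs}$ and the flow direction span an invariant hyperplane field $\widehat E$.

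For $\tau\ge0$, the map $D\phi_\tau$ preserves the generator of the flow, and on the quotient of $\widehat E$ by the flow direction it has norm at most $Ce^{(1-\delta)\tau}$. Hence
\[
\|D\phi_\tau|_{\widehat E}\|\le C'(1+\tau)e^{(1-\delta)\tau}.
\]
On $T\widehat M/\widehat E$ it expands by at least $C^{-1}e^{(1+\delta)\tau}$. Fix $\tau$ so large that $e^\tau$ lies strictly between these two bounds, and let $F=\phi_\tau$. The graph transform on line fields transverse to $\widehat E$ is a contraction, so $\widehat E$ has an invariant complement $\widehat E^u$. Give $\widehat E^u$ the quotient norm and declare it orthogonal to $\widehat E$. Then
\[
\|DF|_{\widehat E}\|<e^\tau<\|DF|_{\widehat E^u}\|\quad\text{at every point.}
\]

Let $B$ be a hyperbolic automorphism of $\T^2$ whose unstable eigenvalue exceeds both $e^\tau$ and $\sup\|DF^{-1}\|$. Then $F\times B$ is absolutely partially hyperbolic on $\widehat M\times\T^2$, with
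\[
E^s=E^s_B,\qquad E^c=\widehat E,\qquad E^u=\widehat E^u\oplus E^u_B.
\]
The suspensions $\widehat\W_t$ of the foliations $\W^{cs}_t$ are $F$-invariant and tangent to $\widehat E$. They are pairwise distinct, because they cut the cross-section $M$ in distinct foliations. Their products with the points of $\T^2$ form a continuum of invariant center foliations. The foliations $\widehat\W_t\times\W^s_B$ and $\widehat M\times\W^u_B$ show that $F\times B$ is dynamically coherent.
\end{proof}

The construction uses two center dimensions, one in the unstable plane of $L$ and one along the circle, and it produces trapping regions. So it does not settle Question \ref{question} under the additional hypothesis that $\dim E^c=1$, or that $f$ is transitive.

\begin{thebibliography}{99}

\bibitem{bf} C. Bonatti and J. Franks, \emph{A H\"older continuous vector field tangent to many foliations}, in Modern dynamical systems and applications, Cambridge Univ. Press, 2004.

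\bibitem{bghp} C. Bonatti, A. Gogolev, A. Hammerlindl and R. Potrie, \emph{Anomalous partially hyperbolic diffeomorphisms III: Abundance and incoherence}, Geom. Topol. \textbf{24} (2020).

\bibitem{brin} M. Brin, \emph{On dynamical coherence}, Ergodic Theory Dynam. Systems \textbf{23} (2003).

\bibitem{bbi} M. Brin, D. Burago and S. Ivanov, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of the 3-torus}, J. Mod. Dyn. \textbf{3} (2009).

\bibitem{bp} M. Brin and Ya. Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{38} (1974).

\bibitem{bw} K. Burns and A. Wilkinson, \emph{Dynamical coherence and center bunching}, Discrete Contin. Dyn. Syst. \textbf{22} (2008).

\bibitem{cp} S. Crovisier and R. Potrie, \emph{Introduction to partially hyperbolic dynamics}, lecture notes, ICTP, Trieste, 2015.

\bibitem{fps} T. Fisher, R. Potrie and M. Sambarino, \emph{Dynamical coherence of partially hyperbolic diffeomorphisms of tori isotopic to Anosov}, Math. Z. \textbf{278} (2014).

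\bibitem{franks} J. Franks, \emph{Anosov diffeomorphisms}, in Global Analysis, Proc. Sympos. Pure Math. \textbf{14}, Amer. Math. Soc., 1970.

\bibitem{gour} N. Gourmelon, \emph{Adapted metrics for dominated splittings}, Ergodic Theory Dynam. Systems \textbf{27} (2007).

\bibitem{gromov} M. Gromov, \emph{Partial differential relations}, Springer, 1986.

\bibitem{hps} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. \textbf{583}, Springer, 1977.

\bibitem{mart} S. Martinchich, \emph{Global stability of discretized Anosov flows}, J. Mod. Dyn. \textbf{19} (2023); arXiv:2204.03825.

\bibitem{parry} W. Parry, \emph{Synchronisation of canonical measures for hyperbolic attractors}, Comm. Math. Phys. \textbf{106} (1986).

\bibitem{potrie} R. Potrie, \emph{Partial hyperbolicity and foliations in $\T^3$}, J. Mod. Dyn. \textbf{9} (2015).

\bibitem{survey} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A survey of partially hyperbolic dynamics}, Fields Inst. Commun. \textbf{51}, Amer. Math. Soc., 2007; arXiv:math/0609362.

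\bibitem{hhu} F. Rodriguez Hertz, M. A. Rodriguez Hertz and R. Ures, \emph{A non-dynamically coherent example on $\T^3$}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016); arXiv:1409.0738.

\bibitem{wilk} A. Wilkinson, \emph{Stable ergodicity of the time-one map of a geodesic flow}, Ergodic Theory Dynam. Systems \textbf{18} (1998).

\bibitem{wilk.icm} A. Wilkinson, \emph{Conservative partially hyperbolic dynamics}, Proceedings of the ICM 2010; arXiv:1004.5345.

\end{thebibliography}

\end{document}
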